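\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\s}{\mathbf{s}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}

\title{Optimal Approximation for Interdependent Valuations\\ in Downward-Closed Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For interdependent valuations that are submodular over signals (SOS), random sampling gives a truthful $4$-approximation to the social welfare in every downward-closed environment. The best known lower bound is $2$. We prove that $4$ is optimal, even for single-minded bidders with linear, single-crossing valuations and i.i.d.\ binary signals. This is one case of a general theorem: for every convex class of valuations that is closed under renaming and deleting signals, a random sampling auction is optimal among all ex-post truthful mechanisms, and the optimal ratio has an explicit formula. For one item and three bidders, we also give a truthful auction with the optimal ratio $2$.
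\end{abstract}

\section{Introduction}

A firm bidding for a drilling right would like to see its competitors' surveys before deciding what the right is worth. The interdependent value model of Milgrom and Weber~\cite{MW} captures such situations. Bidder $i$ privately observes a signal $s_i$, and her value is a publicly known function $v_i(\s)$ of everybody's signals. The auctioneer thus needs each report for two purposes: to decide whether to serve the bidder who made it, and to learn how much the other bidders should be valued.

These purposes conflict. A bidder will not reveal good news that makes her lose. With a single item, or more generally a matroid constraint, the conflict disappears under the single-crossing condition, and the optimal welfare can be obtained truthfully~\cite{Ausubel,DM,CFK}. Without any assumption on the valuations, no constant approximation is possible~\cite{EFFG}.

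Eden, Feldman, Fiat, Goldner and Karlin~\cite{EFFGK} showed that diminishing returns to information are enough for a constant. For SOS valuations, their random sampling auction is a $4$-approximation under \emph{every} downward-closed feasibility constraint. It discards a random half of the bidders and uses their signals to evaluate the other half. They also proved a lower bound of $2$ and left the gap open.

Discarding half of the bidders and half of the information looks wasteful, and later work has improved on it for special constraints. Amer and Talgam-Cohen~\cite{AT} obtained the ratio $2$ for binary signals and matroids. For a single item and general signals, Lu, Sun and Zhou~\cite{LSZ} obtained $3.315$, and Feldman~\cite{Feldman} obtained $3$. For general downward-closed environments, to our knowledge, neither bound of~\cite{EFFGK} has been improved.

\subsection*{Our contributions}

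Our first result closes this gap: \emph{the optimal ratio is exactly $4$}. The lower bound holds for mechanisms that are only truthful in expectation and have unlimited computing power. It also holds when all of the following simplifying assumptions are made at once.
\begin{itemize}
\item The valuations are linear and satisfy single crossing.
\item The signals are binary and i.i.d., the mechanism knows their distribution, and only the expected welfare is measured.
\item The constraint is that of a combinatorial auction with single-minded bidders whose bundles are public.
\end{itemize}
For matroids, single crossing gives the ratio $1$ and binary signals give the ratio $2$. In general downward-closed environments, they give no improvement even together.

The optimality of sampling has nothing to do with submodularity. Our main theorem determines the optimal ratio for every class $\C$ of valuations with some mild closure properties. For a valuation $f$ in the class, let $F_f(p)$ be the expected fraction of its value that remains when each signal of the other bidders is kept with probability $p$. The largest fraction of the optimal welfare that a truthful mechanism can guarantee is
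\[
\rho(\C)=\inf_{f}\ \max_{0\le p\le 1}\ (1-p)\,F_f(p).
\]
It is attained by the random sampling auction with a suitable, possibly random, sampling rate. A mechanism design problem over all downward-closed environments therefore reduces to a calculation about one valuation at a time. Here are some of the resulting ratios.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c}
Valuations & Optimal ratio & Sampling rate\\ \hline
linear, SOS, or subadditive over signals & $4$ & $1/2$\\
SOS with private share at least $\alpha\le 1/2$ & $4(1-\alpha)$ & $(1-2\alpha)/(2-2\alpha)$\\
SOS with private share at least $\alpha\ge 1/2$ & $1/\alpha$ & $0$\\
degree-$d$ polynomials, or $d$-self-bounding & $(d+1)^{d+1}/d^d$ & $d/(d+1)$
\end{tabular}
\end{center}
In particular, the biased sampling introduced in~\cite{LSZ} is exactly optimal for natural classes. We also obtain a necessary and sufficient condition for a class to admit a constant approximation.

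The lower bound comes from a construction that we call the \emph{decoy tree}. It forces every truthful mechanism to choose, level by level, a fraction of the informed bidders to sacrifice. A potential argument shows that changing this fraction from level to level gains almost nothing over keeping it fixed.

Finally, we return to a single item. We give a simple $2$-approximation for three bidders with arbitrary signal spaces, which is optimal. Universally truthful mechanisms cannot beat $3$ in this setting~\cite{Feldman}, so the two notions of truthfulness have different optimal ratios. We do not settle the single-item problem for four or more bidders. There the optimal ratio under truthfulness in expectation lies between $2$ and $3$.

\subsection*{Related works}

The sampling auction is due to~\cite{EFFGK}, and its analysis with an arbitrary fixed rate is due to~\cite{LSZ}. A similar partition mechanism appears in impartial selection~\cite{AFPT}. Our upper bound adds only a minimax argument to these ideas; the main work is the matching lower bound. For \emph{deterministic} mechanisms in downward-closed environments, a lower bound of $n-1$ under SOS and single crossing is proved in~\cite{EFFGK} and matched in~\cite{Feldman}.

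For linear valuations, our Lemma~\ref{lem:path} is a weighted form of the fact that an acyclic digraph may have no directed cut with much more than a quarter of its edges~\cite{ABGLS}. Directed cuts also underlie Feldman's lower bound of $3$, which applies to lotteries over deterministic truthful mechanisms. Her notions of source score and nominee are the starting point of our three-bidder auction.

Private valuation functions are studied in~\cite{EGZ,EFGMM,EFMM}, and the complexity of computing an optimal mechanism in~\cite{LMX}. All valuation functions in this paper are public.

\section{Preliminaries}

There are $n$ bidders. Bidder $i$ has a signal $s_i$ from a set $\mathcal S_i\subseteq\mathbb R_{\ge0}$ that contains $0$. Her value for being served is $v_i(\s)\ge0$, which is weakly increasing in every signal and strictly increasing in $s_i$. For $A\subseteq[n]$, the profile $\s_A$ agrees with $\s$ on $A$ and is $0$ elsewhere. The sets of bidders that can be served together form a downward-closed family $\mathcal F$, and $\OPT(\s)=\max_{W\in\mathcal F}\sum_{i\in W}v_i(\s)$. The bidders are \emph{single-minded} if each wants a public bundle of items and $\mathcal F$ consists of the sets of bidders with disjoint bundles.

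A mechanism maps the reports to a random set in $\mathcal F$ and to payments. Let $x_i(\s)$ be the probability that $i$ is served, $P_i(\s)$ her expected payment, and $\ALG(\s)=\sum_i x_i(\s)v_i(\s)$. The mechanism is an \emph{$a$-approximation} if $\ALG(\s)\ge\OPT(\s)/a$ for every $\s$.

\begin{definition}
A mechanism is ex-post incentive compatible (IC) if for all $i$, $\s$ and $s_i'$,
\[
x_i(\s)v_i(\s)-P_i(\s)\ \ge\ x_i(s_i',\s_{-i})v_i(\s)-P_i(s_i',\s_{-i}).
\]
It is ex-post individually rational (IR) if the left side is always nonnegative. It is universally truthful if it is a lottery over deterministic ex-post IC \& IR mechanisms.
\end{definition}

Ex-post IC only requires truthfulness in expectation. We use the standard characterization and omit the payments from now on.

\begin{lemma}[\cite{RT,EFFGK}]\label{lem:mono}
In an ex-post IC mechanism, each $x_i$ is nondecreasing in $s_i$. Conversely, every allocation rule with this property has payments that make it ex-post IC \& IR.
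\end{lemma}

A valuation $v$ is \emph{SOS} if $v(s_j',\s_{-j})-v(s_j,\s_{-j})$ is nonincreasing in $\s_{-j}$ for all $j$ and $s_j'\ge s_j$. It is \emph{subadditive over signals} if $v(\s_{A\cup B})\le v(\s_A)+v(\s_B)$ for all $\s$, $A$ and $B$. Every SOS valuation is subadditive over signals. The valuations satisfy \emph{single crossing} if raising $s_j$ always increases $v_j$ at least as much as it increases any other $v_i$.

To treat all classes of valuations together, we describe how a value depends on the other bidders' signals by the monotone set function
\[
f_{i,\s}(A)=v_i(\s_{A\cup\{i\}}),\qquad A\subseteq[n]\setminus\{i\}.
\]

\begin{definition}\label{def:class}
A family $\C$ of nonnegative monotone set functions on finite ground sets is an \emph{admissible class} if:
\begin{enumerate}
\item it contains the nonnegative constant functions;
\item it is closed under nonnegative linear combinations of functions on the same ground set;
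\item whenever $f\in\C$ has ground set $E$, and $\sigma$ is an injection from a subset of $E$ to a finite set $E'$, the function $A\mapsto f(\sigma^{-1}(A))$ on $E'$ belongs to $\C$.
\end{enumerate}
An instance is \emph{of class $\C$} if $f_{i,\s}\in\C$ for all $i$ and $\s$.
\end{definition}

The third condition says that we may rename signals, set some of them to zero, and add irrelevant ones. For example, the submodular functions and the subadditive functions form admissible classes. SOS instances are of the former class.

Let $\C_1$ be the set of $f\in\C$ that take the value $1$ on their whole ground set $E$. Let $R_p\subseteq E$ contain each element independently with probability $p$. For $f\in\C_1$ define
\[
F_f(p)=\E[f(R_p)],\qquad \rho(f)=\max_{0\le p\le1}(1-p)F_f(p),\qquad \rho(\C)=\inf_{f\in\C_1}\rho(f).
\]
The polynomial $F_f$ maps $[0,1]$ into $[0,1]$ and satisfies $F_f(1)=1$. It is $|E|$-Lipschitz, because $R_p$ and $R_q$ can be coupled to differ with probability at most $|E|\,|p-q|$.

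\section{Random Sampling Auction}

Let $\pi$ be a probability distribution on $[0,1]$. The auction of~\cite{EFFGK} is the following one with $\pi$ concentrated at $1/2$.

\medskip
\noindent\textbf{Random Sampling Mechanism}
\begin{itemize}
\item Draw $p$ from $\pi$. Put each bidder in the sample $A$ independently with probability $p$.
\item For each $i\notin A$, let $w_i=v_i(\s_{A\cup\{i\}})$.
\item Serve a set $W\in\mathcal F$ disjoint from $A$ that maximizes $\sum_{i\in W}w_i$. Break ties by a fixed order on $\mathcal F$.
\end{itemize}

The best rate may differ from one valuation to another, while the auction must use one rate for all bidders. The next lemma shows that randomizing the rate removes this difficulty.

\begin{lemma}\label{lem:minimax}
For every admissible class $\C$ there is a distribution $\pi$ on $[0,1]$ such that
\[
\int(1-p)F_f(p)\,d\pi(p)\ge\rho(\C)\qquad\text{for all } f\in\C_1.
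\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of functions $p\mapsto(1-p)F_f(p)$ with $f\in\C_1$. Adding irrelevant elements to the ground set does not change $F_f$, and $F_f$ is linear in $f$. By Definition~\ref{def:class}, $\mathcal G$ is therefore a convex subset of $C[0,1]$. The probability measures on $[0,1]$ form a convex set that is compact in the weak-$*$ topology, and $\int g\,d\pi$ is linear and continuous in each argument. Sion's minimax theorem~\cite{Sion} gives
\[
\max_\pi\inf_{g\in\mathcal G}\int g\,d\pi=\inf_{g\in\mathcal G}\max_\pi\int g\,d\pi=\inf_{g\in\mathcal G}\max_p g(p)=\rho(\C).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\C$ be admissible and let $\pi$ satisfy Lemma~\ref{lem:minimax}. The Random Sampling Mechanism is universally truthful, and $\ALG(\s)\ge\rho(\C)\,\OPT(\s)$ at every profile of every instance of class $\C$.
\end{theorem}

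\begin{proof}
\textbf{Monotonicity:} Fix $A$. A bidder in $A$ is never served. If $i\notin A$ raises her signal, then $w_i$ increases and no other $w_j$ changes. So if she was served, she is still served.

\textbf{Approximation:} Let $O$ be an optimal set at $\s$. The set $O\setminus A$ is feasible, and $v_i(\s)\ge w_i$. Hence
\[
\ALG(\s)\ge\E\sum_{i\in O\setminus A}w_i=\sum_{i\in O}\int(1-p)\,\E[f_{i,\s}(R_p)]\,d\pi(p)\ge\rho(\C)\sum_{i\in O}v_i(\s).
\]
The last step applies Lemma~\ref{lem:minimax} to $f_{i,\s}/v_i(\s)$ for each $i$ with $v_i(\s)>0$.
\end{proof}

\section{Decoy Tree}

We now show that no truthful mechanism does better. A single member of the class is enough to build a hard instance.

\begin{theorem}\label{thm:lower}
Let $\C$ be admissible, $f\in\C_1$ and $\epsilon>0$. There is an instance of class $\C$ with single-minded bidders, signals in $\{0,1\}$ and single-crossing valuations, and an i.i.d.\ distribution of the signals, such that every ex-post IC mechanism satisfies
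\[
\E[\ALG(\s)]<(\rho(f)+\epsilon)\,\E[\OPT(\s)].
\]
If the ground set of $f$ has one element, the valuations are affine functions of the signals, with constant term zero when $f(\emptyset)=0$.
\end{theorem}

We first explain the idea. Call a bidder \emph{high} if her signal is $1$. High bidders are rare, and a bidder's value comes almost entirely from other bidders' signals. By monotonicity, a mechanism that serves many low bidders of a group must serve a comparable fraction of its high bidders.

We arrange the groups in a tree. To move down from a group, the mechanism gives up a small subset of it. The more high bidders it gives up, the more valuable the groups below become. The optimum gives up almost all the high bidders and serves everyone else, which a truthful mechanism cannot do. The mechanism may instead give up only some of the high bidders. Each such choice leads to a different group, a decoy, which has high bidders of its own and poses the same problem again.

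\subsection*{The instance}

Write $F=F_f$, and let the ground set of $f$ be $[k]$. We may assume $k\ge1$ by adding an irrelevant element. Fix an integer $N>(k+1)^2$ and let $L=N^2$.

\medskip\noindent\textbf{Bidders.} The tree has levels $1,\dots,L$, and level $1$ consists of the root. Suppose that level $\ell$ has been constructed and has $n_\ell$ nodes. Set
\[
K_\ell=\left\lceil 3N^2\ln(2N^4n_\ell)\right\rceil .
\]
Each node $u$ of level $\ell$ has its own \emph{block} $B_u$ of $NK_\ell$ new bidders. If $\ell<L$, then $u$ has one child for each subset of $B_u$ of size at most $K_\ell$, including the empty set. We identify a node of level $\ell$ with the sequence $(S_1,\dots,S_{\ell-1})$ of subsets that leads to it.

\medskip\noindent\textbf{Feasible sets.} A \emph{path} is a sequence $Q=(S_1,\dots,S_L)$ such that, with $u_\ell=(S_1,\dots,S_{\ell-1})$, we have $S_\ell\subseteq B_{u_\ell}$ and $|S_\ell|\le K_\ell$ for all $\ell$. Let
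\[
T(Q)=\bigcup_{\ell=1}^L\left(B_{u_\ell}\setminus S_\ell\right).
\]
A set is feasible if it is contained in $T(Q)$ for some path $Q$.

\medskip\noindent\textbf{Valuations.} For a node $u=(S_1,\dots,S_{\ell-1})$, put
\[
q_u(j)=\frac{1}{NK_t}\Big(1-\frac1N\Big)^{\ell-1-t}\qquad\text{for } j\in S_t,\ t<\ell,
\]
and $q_u(j)=0$ for every other bidder $j$. These numbers sum to at most $1$. Give the remaining probability to a symbol $\bot$, and let
\[
m_u(\s)=\sum_j q_u(j)\,s_j .
\]
Draw $J_1,\dots,J_k$ independently from $q_u$. Let $R(\s)$ be the set of $e\in[k]$ for which $J_e$ is a high bidder. Let $R'(\s)$ be the set of $e\in R(\s)$ for which $J_e$ differs from $J_1,\dots,J_{e-1}$. Define $\varphi_u(\s)=\E[f(R'(\s))]$, and
\[
v_i(\s)=\frac{\varphi_u(\s)+s_i/N}{NK_\ell}\qquad\text{for } i\in B_u .
\]
Note that $\varphi_u$ does not depend on the signals in $B_u$. When $k=1$, it is simply $f(\emptyset)+(1-f(\emptyset))\,m_u$, which gives the last assertion of the theorem.

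The set $R(\s)$ contains each element independently with probability $m_u(\s)$. Its subset $R'(\s)$ equals $R(\s)$ unless some bidder is drawn twice, which has probability at most $k^2\max_jq_u(j)\le k^2/N$. Therefore
\begin{equation}\label{eq:phi}
F(m_u(\s))-\frac{k^2}{N}\ \le\ \varphi_u(\s)\ \le\ F(m_u(\s)).
\end{equation}

\begin{lemma}\label{lem:valid}
The instance is of class $\C$, satisfies single crossing, and can be realized with single-minded bidders.
\end{lemma}

\begin{proof}
Fix $i\in B_u$, a profile $\s$, and the draws $J_1,\dots,J_k$. The map $\sigma(e)=J_e$ is an injection from $R'(\s)$ to $[n]\setminus\{i\}$, and $R'(\s_{A\cup\{i\}})=\sigma^{-1}(A)$. So $f_{i,\s}$ is a constant plus a nonnegative combination of functions of the form $f(\sigma^{-1}(A))$. It belongs to $\C$.

Suppose that a bidder $j$ of level $t$ raises her signal. Her own value increases by $1/(N^2K_t)$. For another bidder $i\in B_u$ of level $\ell$, the set $R'$ changes only if $j$ is drawn. Hence $v_i$ increases by at most
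\[
\frac{k\,q_u(j)}{NK_\ell}\le\frac{k}{N^2K_tK_\ell}<\frac1{N^2K_t}.
\]
This is single crossing.

Say that two bidders \emph{conflict} if no feasible set contains both. We claim that a nonempty set $W$ without conflicts is feasible. Let $i\in B_u$ be a member of $W$ of the largest level, and extend $u=(S_1,\dots,S_{\ell-1})$ by empty sets to a path $Q$. Any $j\in W$ lies together with $i$ in some $T(Q')$, and $Q'$ must pass through $u$. Since the level of $j$ is at most $\ell$, either $j\in B_u$ or $j\in B_{u_t}\setminus S_t$ for some $t<\ell$. In both cases $j\in T(Q)$, which proves the claim.

Now create one private item for each bidder and one shared item for each conflicting pair. Let each bidder want all of her items. The feasible sets are exactly the sets of bidders with disjoint bundles.
\end{proof}

\noindent\textbf{Signals.} Each bidder is high independently with probability $1/N$. Let $H$ be the set of high bidders. Call a profile \emph{regular} if
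\[
\big|\,|H\cap B_u|-K_\ell\,\big|\le K_\ell/N\qquad\text{for every level $\ell$ and every node $u$ of level $\ell$.}
\]
By the Chernoff bound, a given node of level $\ell$ violates this with probability at most $2e^{-K_\ell/(3N^2)}\le1/(N^4n_\ell)$. A union bound over the $N^2$ levels gives
\begin{equation}\label{eq:reg}
\Pr[\s\text{ is not regular}]\le1/N^2 .
\end{equation}

For a profile and a path, write $p_\ell=|H\cap S_\ell|/K_\ell\in[0,1]$ and $m_\ell=m_{u_\ell}(\s)$. The definition of $q_u$ gives
\begin{equation}\label{eq:rec}
m_1=0,\qquad m_{\ell+1}=m_\ell+\frac{p_\ell-m_\ell}{N},
\end{equation}
where we use the recurrence to define $m_{L+1}$. All the $m_\ell$ lie in $[0,1]$.

\subsection*{Analysis}

The optimum obtains almost one unit of welfare from each level.

\begin{lemma}\label{lem:opt}
At every regular profile, $\OPT(\s)\ge L\,\big(1-(k+1)^2/N\big)$.
\end{lemma}

\begin{proof}
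Build a path by letting $S_\ell$ consist of $\min\{K_\ell,|H\cap B_{u_\ell}|\}$ high bidders of $B_{u_\ell}$. Then $p_\ell\ge1-1/N$ for all $\ell$. Induction with \eqref{eq:rec} gives $1-m_\ell\le1/N+(1-1/N)^{\ell-1}$, and so
\[
\sum_{\ell=1}^L(1-m_\ell)\le\frac LN+N=\frac{2L}{N}.
\]
The set $T(Q)$ contains at least a $1-1/N$ fraction of each block on the path. By \eqref{eq:phi} and the Lipschitz bound on $F$, its welfare at level $\ell$ is at least
\[
\Big(1-\frac1N\Big)\varphi_{u_\ell}(\s)\ \ge\ 1-k(1-m_\ell)-\frac{k^2}N-\frac1N .
\]
Summing over $\ell$ proves the lemma.
\end{proof}

A truthful mechanism will get about $(1-p_\ell)F(m_\ell)$ from level $\ell$. It could try to make $m_\ell$ large first, and then profit by making $p_\ell$ small. The next lemma shows that the first phase costs as much as the second phase gains.

\begin{lemma}\label{lem:path}
For any $p_1,\dots,p_L\in[0,1]$, with $m_\ell$ given by \eqref{eq:rec},
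\[
\sum_{\ell=1}^L(1-p_\ell)F(m_\ell)\le L\Big(\rho(f)+\frac{k}{2N}\Big).
\]
\end{lemma}

\begin{proof}
Let $G(m)=\int_0^mF(z)\,dz$. Since $F$ is $k$-Lipschitz and $|m_{\ell+1}-m_\ell|\le1/N$,
\[
G(m_{\ell+1})-G(m_\ell)\le(m_{\ell+1}-m_\ell)F(m_\ell)+\frac{k}{2N^2}.
\]
Using $p_\ell-m_\ell=N(m_{\ell+1}-m_\ell)$, we get
\begin{align*}
(1-p_\ell)F(m_\ell)&=(1-m_\ell)F(m_\ell)-N(m_{\ell+1}-m_\ell)F(m_\ell)\\
&\le\rho(f)-N\big(G(m_{\ell+1})-G(m_\ell)\big)+\frac k{2N}.
\end{align*}
The middle terms telescope to $-N\,G(m_{L+1})\le0$.
\end{proof}

\begin{lemma}\label{lem:alg}
Every ex-post IC mechanism satisfies $\E[\ALG(\s)]\le L\,\big(\rho(f)+(k+3)/N\big)$.
\end{lemma}

\begin{proof}
A feasible set meets at most one block in each level. So the terms $s_i/N$ in the valuations contribute at most $L/N$ to the welfare.

Consider the remaining terms. Let $i\in B_u$. The function $\varphi_u$ does not depend on $s_i$, and $s_i$ is independent of the other signals. By Lemma~\ref{lem:mono},
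\[
\E[x_i(\s)\varphi_u(\s)]\le\E[x_i(1,\s_{-i})\varphi_u(\s)]=N\,\E[s_i\,x_i(\s)\varphi_u(\s)].
\]
This is the only use of truthfulness. Divide by $NK_\ell$, where $\ell$ is the level of $u$, and sum over all bidders. Whatever set the mechanism serves is contained in some $T(Q)$. Hence
\begin{equation}\label{eq:count}
\E[\ALG(\s)]\le\frac LN+\E\left[\max_Q\sum_{\ell=1}^L\varphi_{u_\ell}(\s)\,\frac{|H\cap(B_{u_\ell}\setminus S_\ell)|}{K_\ell}\right].
\end{equation}

At a regular profile, the fraction in \eqref{eq:count} is at most $1+1/N-p_\ell$, for every path. By \eqref{eq:phi} and Lemma~\ref{lem:path}, the maximum is then at most
\[
\frac LN+\max_Q\sum_{\ell=1}^L(1-p_\ell)F(m_\ell)\le L\Big(\rho(f)+\frac{k}{2N}+\frac1N\Big).
\]
At any profile the maximum is at most $LN$. By \eqref{eq:reg}, the irregular profiles contribute at most $L/N$ to the expectation. Adding these bounds proves the lemma.
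\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Lemma~\ref{lem:valid} gives the required properties of the instance. By \eqref{eq:reg} and Lemmas~\ref{lem:opt} and~\ref{lem:alg}, every ex-post IC mechanism has
\[
\frac{\E[\ALG(\s)]}{\E[\OPT(\s)]}\le\frac{\rho(f)+(k+3)/N}{(1-1/N^2)\,\big(1-(k+1)^2/N\big)}.
\]
The right side tends to $\rho(f)$ as $N\to\infty$.
\end{proof}

We have not optimized the number of bidders. Since $n_{\ell+1}\le n_\ell2^{NK_\ell}$, it is at most doubly exponential in a polynomial of $k/\epsilon$.

\section{Optimal Ratios}

The two bounds together give our main result.

\begin{theorem}\label{thm:main}
Let $\C$ be an admissible class. The largest fraction of the optimal welfare that ex-post IC \& IR mechanisms can guarantee on all downward-closed instances of class $\C$ is exactly $\rho(\C)$. A universally truthful Random Sampling Mechanism attains it. No larger fraction can be guaranteed even for single-minded bidders with single-crossing valuations and i.i.d.\ binary signals, in expectation over a known prior.
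\end{theorem}

\begin{proof}
Theorem~\ref{thm:upper} gives the mechanism. For the converse, choose $f\in\C_1$ with $\rho(f)<\rho(\C)+\epsilon$ and apply Theorem~\ref{thm:lower}. Every ex-post IC mechanism then has $\E[\ALG]<(\rho(\C)+2\epsilon)\,\E[\OPT]$. In particular, the same inequality holds at some profile.
\end{proof}

We now evaluate the formula, starting with the setting of~\cite{EFFGK}.

\begin{corollary}\label{cor:sos}
In downward-closed environments, the optimal approximation ratio of ex-post IC \& IR mechanisms is exactly $4$ for each of the following: linear valuations, SOS valuations, and valuations that are subadditive over signals.
\end{corollary}

\begin{proof}
Take the class of subadditive functions, which covers all three cases. A uniformly random subset has the same distribution as its complement, so $F_f(1/2)\ge1/2$. As in~\cite{EFFGK}, the rate $1/2$ therefore guarantees the fraction $1/4$.

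For the converse, let $f(A)=|A|$ on a ground set with one element. Then $\rho(f)=\max_pp(1-p)=1/4$, and the valuations in Theorem~\ref{thm:lower} are linear with nonnegative coefficients.
\end{proof}

These linear valuations extend to signals in $[0,1]$ or $\mathbb R_{\ge0}$, and a truthful mechanism for the larger signal space restricts to one for $\{0,1\}$. So the lower bound also holds for continuous signals, and for the strong-SOS valuations of~\cite{EFFGK,LSZ}.

Next we allow complementarities between signals. A monotone set function is \emph{$d$-self-bounding} if $\sum_{e\in A}\big(f(A)-f(A\setminus\{e\})\big)\le d\,f(A)$ for every $A$. This notion was brought to interdependent values in~\cite{EFGMM}. Such functions form an admissible class. Nonnegative monotone submodular functions are $1$-self-bounding. Valuations that are polynomials of degree at most $d$ with nonnegative coefficients give $d$-self-bounding functions.

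\begin{lemma}\label{lem:sb}
If $f$ is $d$-self-bounding, then $\E[f(R_p)]\ge p^d f(E)$ for all $p\in[0,1]$.
\end{lemma}

\begin{proof}
Let $F(p)=\E[f(R_p)]$. Differentiating in the inclusion probability of each element gives
\[
pF'(p)=\E\sum_{e\in R_p}\big(f(R_p)-f(R_p\setminus\{e\})\big)\le d\,F(p).
\]
So $F(p)/p^d$ is nonincreasing on $(0,1]$.
\end{proof}

\begin{corollary}
For each integer $d\ge1$, the optimal ratio for the $d$-self-bounding class is $(d+1)^{d+1}/d^d$. The same holds for polynomial valuations of degree at most $d$ with nonnegative coefficients.
\end{corollary}

\begin{proof}
The function $(1-p)p^d$ attains its maximum $d^d/(d+1)^{d+1}$ at $p=d/(d+1)$. By Lemma~\ref{lem:sb}, this rate gives the claimed ratio. For the converse, let $f$ be the indicator function of the whole ground set $[d]$. Then $F_f(p)=p^d$, and the valuations of the decoy tree are polynomials of the required form.
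\end{proof}

In many applications, part of a bidder's value does not depend on anyone else. Say that the \emph{private share} is at least $\alpha$ if $v_i(\s_{\{i\}})\ge\alpha\,v_i(\s)$ for all $i$ and $\s$.

\begin{corollary}
For SOS valuations with private share at least $\alpha\in[0,1]$, the optimal ratio is $4(1-\alpha)$ if $\alpha\le1/2$, and $1/\alpha$ if $\alpha\ge1/2$.
\end{corollary}

\begin{proof}
The submodular functions with $f(\emptyset)\ge\alpha f(E)$ form an admissible class. For $f\in\C_1$, Lemma~\ref{lem:sb} with $d=1$, applied to $f-f(\emptyset)$, gives $F_f(p)\ge\alpha+(1-\alpha)p$. Equality holds for $f(A)=\alpha+(1-\alpha)|A|$ on one element, whose decoy tree has affine valuations.

It remains to maximize $(1-p)(\alpha+(1-\alpha)p)$ on $[0,1]$. If $\alpha\le1/2$, the maximum is $1/(4(1-\alpha))$, at $p=(1-2\alpha)/(2-2\alpha)$. Otherwise it is $\alpha$, at $p=0$.
\end{proof}

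So once half of each value is private, it is optimal in the worst case to ignore interdependence when choosing the winners. Finally, we can say exactly when a constant ratio is possible.

\begin{corollary}
An admissible class $\C$ has an ex-post IC \& IR constant approximation in downward-closed environments if and only if $\inf_{f\in\C_1}F_f(p)>0$ for some $p<1$.
\end{corollary}

\begin{proof}
If such a $p$ exists, then $\rho(\C)>0$. Conversely, suppose that $\rho=\rho(\C)>0$, and let $p_0=1-\rho/2$. For $p\le p_0$ we have $(1-p)F_f(p)\le F_f(p_0)$, since $F_f$ is nondecreasing. For $p\ge p_0$ we have $(1-p)F_f(p)\le\rho/2$. As $\rho(f)\ge\rho$, it follows that $F_f(p_0)\ge\rho$ for every $f\in\C_1$.
\end{proof}

\section{Three Bidders}

The decoy tree relies on a rich feasibility constraint. For a single item, the lower bound of $2$ from~\cite{EFFGK} uses two bidders, for whom a fair coin is already optimal. We show that $2$ remains achievable with three bidders and arbitrary signal spaces.

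For each bidder $k\in\{1,2,3\}$, define her \emph{score} and her \emph{nominee} by
\[
D_k=\max_{i\ne k}v_i(\s_{\{k\}}),\qquad \nu(k)=\operatorname*{arg\,max}_{i\ne k}v_i(\s_{\{k,i\}}),
\]
with ties broken by a fixed order. The score is the one used in~\cite{Feldman}. Our nominee differs from hers in that each rival is also credited with her own signal. Let $D=D_1+D_2+D_3$.

\medskip
\noindent\textbf{Nomination Mechanism}
\begin{itemize}
\item If $D>0$, choose a bidder $k$ with probability $D_k/D$. Give the item to $k$ or to $\nu(k)$, each with probability $1/2$.
\item If $D=0$, give the item with probability $1/2$ to the bidder who maximizes $v_i(\s_{\{i\}})$, with ties broken by a fixed order. Otherwise keep it.
\end{itemize}

\begin{theorem}
For one item and three bidders whose valuations are subadditive over signals, the Nomination Mechanism is an ex-post IC \& IR $2$-approximation.
\end{theorem}

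\begin{proof}
\textbf{Monotonicity:} When $D>0$,
\[
x_i(\s)=\frac12\cdot\frac{D_i+\sum_{k\ne i:\ \nu(k)=i}D_k}{D_i+\sum_{k\ne i}D_k}.
\]
Raising $s_i$ weakly increases $D_i$ and leaves the other scores unchanged. A bidder who nominated $i$ still does so. The fraction is at most $1$, so adding the same amount to its numerator and denominator cannot decrease it. Thus $x_i$ does not decrease. The rule for $D=0$ is also monotone. If raising $s_i$ makes $D$ positive, then $D=D_i$ and $x_i$ becomes $1/2$, its largest possible value.

\textbf{Approximation:} If $D=0$, subadditivity gives $v_i(\s)=v_i(\s_{\{i\}})$ for all $i$, and the claim is immediate. Let $D>0$. Write $v_i=v_i(\s)$, let $o$ be a bidder of highest value, and let $j$ and $k$ be the other two. We must show that
\[
\Delta_o+\Delta_j+\Delta_k\ge0,\qquad\text{where }\ \Delta_i=D_i\,(v_i+v_{\nu(i)}-v_o).
\]
Clearly $\Delta_i\ge0$ if $i=o$ or $\nu(i)=o$. Up to symmetry, two cases remain.

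Suppose that $\nu(j)=k$ and $\nu(k)=j$. Then
\[
v_j+v_k\ge v_o(\s_{\{k,o\}})+v_o(\s_{\{j,o\}})\ge v_o,
\]
so $\Delta_j$ and $\Delta_k$ are both nonnegative.

Suppose that $\nu(k)=j$ and $\nu(j)=o$. Then $v_j\ge v_o(\s_{\{k,o\}})$. Subadditivity gives
\[
v_o\le v_o(\s_{\{k,o\}})+v_o(\s_{\{j\}})\le v_j+D_j,
\]
so $\Delta_k\ge-D_kD_j$. Also $v_j\ge\max\{v_j(\s_{\{k\}}),v_o(\s_{\{k\}})\}=D_k$, so $\Delta_j=D_jv_j\ge D_jD_k$. Hence $\Delta_j+\Delta_k\ge0$.
\end{proof}

The ratio $2$ is optimal: add a bidder with one signal and value zero to the two-bidder instance of~\cite{EFFGK}. Feldman~\cite[Theorem~3.9]{Feldman} proves that no universally truthful mechanism has a ratio below $3$ for three bidders with SOS valuations. In this setting, the optimal ratio is therefore $2$ under truthfulness in expectation and $3$ under universal truthfulness. In general downward-closed environments, Theorem~\ref{thm:main} shows that the two notions have the same optimal ratio for every admissible class.

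\end{document}
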